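\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thrm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\title{Moduli spaces of polarized abelian surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of $(1,t)$-polarized complex abelian surfaces is of general type for every integer $t>90$, and for $27$ smaller values of $t$. These include the supersingular primes $59$ and $71$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{A}_t$ be the moduli space of complex abelian surfaces with a polarization of type $(1,t)$. It is the quotient of the Siegel upper half-space $\mathbb{H}_2$ by the paramodular group $\Gamma_t$, and it is a classical problem to determine its Kodaira dimension. For a number of small $t$ the threefold $\mathcal{A}_t$ is unirational (see for example \cite{GP}). Gritsenko \cite{Gr} showed that it has positive geometric genus for all but twenty values of $t$, the largest of which is $36$.

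General type has been proved for special levels. O'Grady \cite{OG} treated $t=p^2$ for primes $p\ge 17$, and Gritsenko and Sankaran \cite{GS} improved this to $p\ge 11$. Sankaran \cite{Sa} treated primes $t\ge 173$. Erdenberger \cite{Er} extended this to all primes other than
$$2,\ 3,\ 5,\ 7,\ 11,\ 13,\ 17,\ 19,\ 23,\ 29,\ 31,\ 41,\ 47,\ 59,\ 71.$$
These are the supersingular primes. As explained in \cite{Sa2}, they appear because the method needs a Jacobi cusp form of weight two. As far as we know, the literature contains no explicit bound beyond which $\mathcal{A}_t$ is of general type for arbitrary $t$, and no proof of general type at a level that has no such Jacobi form. This note supplies both.

\begin{thrm}\label{main}
Let $t\ge 37$ be an integer that does not belong to the set
$$\mathcal{S}=\{38,\dots,42,\ 44,\dots,52,\ 54,\,55,\,56,\,60,\,62,\,63,\,64,\,66,\,70,\,72,\,80,\,84,\,90\}.$$
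Then $\mathcal{A}_t$ is of general type. In particular, $\mathcal{A}_t$ is of general type for every $t>90$.
\end{thrm}

We first show that a single cusp form of weight two forces general type, at any level. A congruence between orders of vanishing takes the place of the usual analysis of singularities and boundary components. This leaves finitely many levels. For these we lift products of theta functions to canonical forms, and prove that the canonical map is generically finite by computing the leading term of a Jacobian. We do not decide whether $\mathcal{A}_t$ is of general type for the $27$ values in $\mathcal{S}$, and we prove nothing new for $t\le 36$.

\section{Preliminaries}

The group $\Gamma_t\subset\mathrm{Sp}_4(\mathbb{Q})$ is the stabilizer of a lattice $\Lambda\subset\mathbb{Q}^4$ on which the symplectic form has type $(1,t)$. For $Z=\left(\begin{smallmatrix}\tau&z\\ z&w\end{smallmatrix}\right)\in\mathbb{H}_2$ we write
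$$q=\mathbf{e}(\tau),\qquad \zeta=\mathbf{e}(z),\qquad s=\mathbf{e}(tw),\qquad dZ=d\tau\wedge dz\wedge dw,$$
where $\mathbf{e}(x)=e^{2\pi i x}$. Let $J^{\mathrm{cusp}}_{k,t}$ be the space of Jacobi cusp forms of weight $k$ and index $t$ \cite{EZ}. By \cite{Gr}, if $\phi=\sum c(n,r)q^n\zeta^r$ is a nonzero element of $J^{\mathrm{cusp}}_{k,t}$, then its \emph{Gritsenko lift}
\begin{equation}\label{lift}
\mathrm{Grit}(\phi)=\sum_{n,m\ge 1}\ \sum_{r\in\mathbb{Z}}\ \sum_{d\mid (n,r,m)}d^{k-1}c\Big(\frac{nm}{d^2},\frac{r}{d}\Big)\,q^n\zeta^r s^m
\end{equation}
is a nonzero cusp form of weight $k$ for $\Gamma_t$.

By Skoruppa and Zagier \cite{SZ}, $J^{\mathrm{cusp}}_{2,t}$ is nonzero if and only if there is a newform of weight two on $\Gamma_0(M)$, for some $M\mid t$, whose functional equation has sign $-1$. Explicitly \cite{EZ,SZ},
\begin{equation}\label{dim}
\dim J^{\mathrm{cusp}}_{2,t}=\Big\lceil\frac{d(t)}{2}\Big\rceil-1+\sum_{j=1}^{t}\Big(\dim S_{2j+2}(\mathrm{SL}_2(\mathbb{Z}))-\Big\lfloor\frac{j^2}{4t}\Big\rfloor\Big),
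\end{equation}
where $d(t)$ is the number of divisors of $t$. This dimension is positive for all $t>180$ (see \cite[Section 3]{GHS}).

In weight three we use theta blocks. Let $\eta$ be the Dedekind eta function and put
$$\vartheta_a=q^{1/8}(\zeta^{a/2}-\zeta^{-a/2})\prod_{n\ge1}(1-q^n)(1-q^n\zeta^a)(1-q^n\zeta^{-a}).$$
For integers $1\le a\le b$, the \emph{theta quark} of Gritsenko, Skoruppa and Zagier \cite{GSZ} is
$$Q_{a,b}=\frac{\vartheta_a\vartheta_b\vartheta_{a+b}}{\eta}=-\sum_{x,y\in\mathbb{Z}}\Big(\frac{x+y}{3}\Big)q^{(x^2-xy+y^2)/3}\zeta^{ax+by}.$$
It is a holomorphic Jacobi form of weight one and index $N=a^2+ab+b^2$, with a character of order three. For the term $q^n\zeta^r$ indexed by $(x,y)$ we have
$$3(4nN-r^2)=\big((a+2b)x-(2a+b)y\big)^2\equiv N(x+y)^2\pmod 3.$$
So $Q_{a,b}$ is a cusp form if $3\nmid N$. By a \emph{block} of index $t$ we mean a product of three theta quarks whose indices add up to $t$ and are not all divisible by $3$. Every block lies in $J^{\mathrm{cusp}}_{3,t}$. The lifts of blocks are Borcherds products \cite{GPY}, but we only need their first few terms, which we compute from \eqref{lift}.

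Finally we recall some facts about compactifications \cite{AMRT,Mu}. Choose a neat normal subgroup $\Gamma'\subset\Gamma_t$ of finite index and put $G=\Gamma_t/\Gamma'$. Then $\Gamma'\backslash\mathbb{H}_2$ has a $G$-equivariant smooth projective toroidal compactification $Y$ whose boundary $D$ has normal crossings. The Hodge bundle extends to a $G$-equivariant bundle $\mathbb{E}$ of rank two on $Y$, and there is an equivariant isomorphism
\begin{equation}\label{KS}
\mathrm{Sym}^2\,\mathbb{E}\cong\Omega^1_Y(\log D).
\end{equation}
Modular forms of weight $k$ for $\Gamma_t$ are the $G$-invariant sections of $(\det\mathbb{E})^k$, and cusp forms vanish along $D$. Up to a constant, the determinant of \eqref{KS} sends a form $F$ of weight three to $F\,dZ$.

\section{Proof of Theorem \ref{main}}

The proof has three steps. The first two give criteria for general type, and the third applies them. \\

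Step 1. Multiplication by powers of a cusp form of low weight is the method of \cite{GS,Sa,Er}. We show that in weight two it meets no obstruction at any level. The estimate \eqref{age} below is a logarithmic version of the Reid--Tai estimate \cite{Tai}, and part (i) is Freitag's criterion \cite{Fr}.

\begin{prop}\label{two}
Let $X$ be a smooth projective model of $\mathcal{A}_t$, and let $F\ne0$ be a cusp form of weight $k$ for $\Gamma_t$. \\
(i) If $k=3$, then $F\,dZ$ is regular on $X$. \\
(ii) If $k=2$, then $F^nH\,(dZ)^{\otimes n}$ is regular on $X$ for every modular form $H$ of weight $n$ for $\Gamma_t$. Hence $\mathcal{A}_t$ is of general type.
\end{prop}

\begin{proof}
We first show that a cusp form of weight two vanishes on the fixed locus of every involution $\gamma\ne\pm1$ in $\Gamma_t$. The eigenlattices $\Lambda_\pm\subset\Lambda$ of $\gamma$ are orthogonal and of rank two, and
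$$2\Lambda\subset\Lambda_+\oplus\Lambda_-\subset\Lambda.$$
An element of $\mathrm{SL}(\Lambda_+)$ that is trivial modulo $2$, extended by the identity on $\Lambda_-$, therefore preserves $\Lambda$. After conjugation in $\mathrm{Sp}_4(\mathbb{Q})$ the fixed locus of $\gamma$ is $\{z=0\}$. For fixed $w$, the restriction of our form is then a cusp form of weight two in $\tau$ for a conjugate of $\Gamma(2)$. It is zero because $X(2)$ has genus zero.

We may assume that there is a birational morphism $X\to Y/G$. Let $\widetilde X$ be the normalization of $X$ in the function field of $Y$, and let $\pi:\widetilde X\to Y$ be the induced $G$-equivariant birational morphism. Fix a prime divisor $P\subset X$, a prime divisor $\widetilde P\subset\widetilde X$ above it, and a general point $x\in\widetilde P$. Let $\ell$ be the ramification index. There are local coordinates $x_1,x_2,x_3$ at $x$ with $\widetilde P=\{x_1=0\}$ such that $x_1^\ell,x_2,x_3$ are local coordinates on $X$. There is also an element $g\in G$ fixing $x$ with
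$$g^*x_1=\mathbf{e}(1/\ell)\,x_1,\qquad g^*x_2=x_2,\qquad g^*x_3=x_3.$$
For a holomorphic germ $f$ at $x$ put $\nu(f)=\mathrm{ord}_{x_1}(f)/\ell$. If $f\ne0$ and $g^*f=\mathbf{e}(\lambda)f$, then $\nu(f)\equiv\lambda\pmod 1$.

The point $y=\pi(x)$ is fixed by $g$. Choose a local frame $\omega_1,\omega_2$ of $\mathbb{E}$ at $y$ with $g^*\omega_i=\mathbf{e}(\theta_i)\omega_i$. Put $\theta=\{\theta_1+\theta_2\}$, where braces denote the fractional part. By \eqref{KS}, the products $\omega_1^2,\omega_1\omega_2,\omega_2^2$ form a frame of $\Omega^1_Y(\log D)$. Their pullbacks are linear combinations, with holomorphic coefficients, of the $g$-invariant forms
$$dx_1/x_1,\qquad dx_2,\qquad dx_3.$$
Let $J\neq0$ be the determinant of the coefficient matrix. The entries in the row of $\omega_i\omega_j$ are multiplied by $\mathbf{e}(\theta_i+\theta_j)$ under $g^*$. Hence
\begin{equation}\label{age}
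\nu(J)\ge\{2\theta_1\}+\theta+\{2\theta_2\},\qquad \nu(J)\equiv3\theta\pmod1.
\end{equation}
Write $\pi^*F=f\cdot\pi^*(\omega_1\wedge\omega_2)^k$. Since $F$ is invariant we have $\nu(f)\equiv-k\theta$, and so
\begin{equation}\label{cong}
\nu(fJ)\equiv(3-k)\,\theta\pmod 1.
\end{equation}
Moreover $\nu(fJ)>0$. Indeed, if $y\in D$ then $\pi(\widetilde P)\subset D$, and $\nu(f)>0$ because $F$ is a cusp form. If $y\notin D$ then the three pulled back forms are holomorphic, so the first column of the matrix is divisible by $x_1$.

We claim that $\nu(fJ)\ge1$ for $k=2,3$. For $k=3$ this is now clear from \eqref{cong}. Suppose that $k=2$ and $\nu(fJ)<1$. Then $\nu(fJ)=\theta>0$ by \eqref{cong}, and \eqref{age} forces $\nu(f)=0$ and $2\theta_1,2\theta_2\in\mathbb{Z}$. Since $x$ is general, $F$ does not vanish at $y$. In particular $y\notin D$. Since $\theta\neq 0$, the eigenvalues of $g$ on $\mathbb{E}_y$ are $1$ and $-1$. Let $Z\in\mathbb{H}_2$ lie above $y$, and let $\gamma\in\Gamma_t$ be a lift of $g$ that fixes $Z$. The stabilizer of $Z$ in $\mathrm{Sp}_4(\mathbb{R})$ acts faithfully on the fibre of the Hodge bundle, so $\gamma$ is an involution different from $\pm1$. By the first paragraph $F(Z)=0$. This contradiction proves the claim.

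As a section of $\Omega^3_X(\log P)$, the form in (i) has order $\nu(fJ)\ge1$ along $P$. As a section of $\Omega^3_X(\log P)^{\otimes n}$, the form in (ii) has order at least $n\,\nu(fJ)\ge n$ along $P$. So both are regular along $P$, and $P$ was arbitrary. The space of modular forms of weight $n$ has dimension $\gg n^3$ for sufficiently divisible $n$, which gives the last assertion.
\end{proof}

Step 2. We now give a test for the algebraic independence of lifts of blocks. For a block $\phi=Q_{a_1,b_1}Q_{a_2,b_2}Q_{a_3,b_3}$ put $c_i=a_i+b_i$. Call the nine numbers $a_i,b_i,c_i$ its \emph{entries}, and define
$$A(\phi)=\max_i c_i,\qquad B(\phi)=c_1+c_2+c_3,\qquad R(\phi)=\max_{i\ne j}\,(c_i+b_j+c_j).$$
Given four blocks $\phi_1,\dots,\phi_4$ of index $t$, let $\sigma=\max_k A(\phi_k)$ and $\rho=\max_k R(\phi_k)$. We attach three integers to each $\phi_k$:
\begin{itemize}
\item $\alpha_k$ is the number of $i$ with $c_i=\sigma$.
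\item $\beta_k=B(\phi_k)$, unless the four numbers $B(\phi_k)$ are all equal. In that case $\beta_k$ is the number of entries of $\phi_k$ equal to $1$.
\item $\varepsilon_k$ is the number of ordered pairs $(i,j)$ with $i\ne j$ and $c_i+b_j+c_j=\rho$, where a pair is counted twice if $a_j=b_j$.
\end{itemize}

\begin{prop}\label{three}
Suppose that $\rho>B(\phi_k)$ for all $k$, and that the $4\times4$ matrix with rows $(1,\beta_k,\alpha_k,\varepsilon_k)$ is invertible. Then the canonical map of a smooth projective model of $\mathcal{A}_t$ is generically finite onto its image. Hence $\mathcal{A}_t$ is of general type.
\end{prop}

\begin{proof}
Let $\phi=\sum_{n\ge1}\phi^{(n)}(\zeta)q^n$ be one of the blocks. Let $\Omega_i$ be the multiset $\{\zeta^{\pm a_i},\zeta^{\pm b_i},\zeta^{\pm c_i}\}$, and let $\Omega$ consist of $\Omega_1,\Omega_2,\Omega_3$ and six copies of $1$. Then
$$\phi=q\,\Pi(\zeta)\prod_{n\ge1}\prod_{\xi\in\Omega}(1-q^n\xi),\qquad \Pi(\zeta)=\prod_a(\zeta^{a/2}-\zeta^{-a/2}),$$
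where $a$ runs over the entries. Write $e_j$ for the elementary symmetric functions of $\Omega$, and $p_2=e_1^2-2e_2$ for the sum of the squares. Expanding the product gives
$$\phi^{(1)}=\Pi,\quad \phi^{(2)}=-e_1\Pi,\quad \phi^{(3)}=(e_2-e_1)\Pi,\quad \phi^{(4)}=(e_1^2-e_1-e_3)\Pi.$$

By \eqref{lift}, the function $\mathrm{Grit}(\phi)/(qs)$ is holomorphic near every point with $q=s=0$ and $\zeta\in\mathbb{C}^\times$, and it is symmetric in $q$ and $s$. It is therefore a holomorphic function of $\zeta$, $u=q+s$ and $v=qs$. Its expansion begins
$$\phi^{(1)}+\phi^{(2)}(q+s)+\phi^{(3)}(q^2+s^2)+\big(\phi^{(4)}+4\Pi(\zeta^2)\big)qs+\cdots.$$
Since $q^2+s^2=u^2-2v$, we obtain
\begin{equation}\label{exp}
\frac{\mathrm{Grit}(\phi)}{qs}\equiv \Pi\cdot(1-e_1u-Ev)\pmod{(u,v)^2},
\end{equation}
where
$$E=e_3-p_2-e_1-4\prod_a(\zeta^{a/2}+\zeta^{-a/2}).$$

Let $F_k=\mathrm{Grit}(\phi_k)$. By \eqref{exp}, the Jacobian of the three functions $\log(F_k/F_1)$, $k=2,3,4$, with respect to $(\log\zeta,u,v)$ is given at $u=v=0$ by the rational function
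$$W(\zeta)=\det\big(1,\ \zeta \Pi_k'/\Pi_k,\ e_{1,k},\ E_k\big)_{1\le k\le4}.$$
Here the subscript $k$ refers to the block $\phi_k$. We determine the leading term of each column as $\zeta\to\infty$.

First, $\Pi=\zeta^{B}\prod_a(1-\zeta^{-a})$. So $\zeta \Pi'/\Pi=B+\mu\zeta^{-1}+O(\zeta^{-2})$, where $\mu$ is the number of entries equal to $1$. Second, $e_{1,k}=\alpha_k\zeta^\sigma+O(\zeta^{\sigma-1})$. Third, we claim that
\begin{equation}\label{lead}
E_k=\varepsilon_k\zeta^\rho+O(\zeta^{\rho-1}).
\end{equation}
The last two terms of $E$ have degree at most $B<\rho$. The terms of $e_3$ are products of three members of $\Omega$, and they are of three kinds.
\begin{itemize}
\item A product with at most one factor from each $\Omega_j$ has degree at most $B<\rho$.
\item Among the products with all three factors in $\Omega_j$, one is $\zeta^{a_j+b_j+c_j}=\zeta^{2c_j}$, and it cancels the term $\zeta^{2c_j}$ of $p_2$. The others have degree at most $2b_j<\rho$. The remaining terms of $p_2$ likewise have degree at most $2\max_j b_j<\rho$.
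\item A product with exactly two factors in $\Omega_j$ has degree at most $R(\phi)\le\rho$. Its degree is $\rho$ exactly when these two factors have product $\zeta^{b_j+c_j}$, the third factor is the member $\zeta^{c_i}$ of some $\Omega_i$ with $i\ne j$, and $c_i+b_j+c_j=\rho$. The two factors can be chosen in two ways if $a_j=b_j$, and in one way otherwise.
\end{itemize}
This proves \eqref{lead}. If all $B(\phi_k)$ are equal, subtract $B$ times the first column from the second and put $\delta=1$. Otherwise put $\delta=0$. Then
$$W(\zeta)=\det(1,\beta_k,\alpha_k,\varepsilon_k)\,\zeta^{\sigma+\rho-\delta}+O(\zeta^{\sigma+\rho-\delta-1}).$$
Thus $W\ne0$, and $F_2/F_1$, $F_3/F_1$, $F_4/F_1$ are algebraically independent. By Proposition \ref{two}(i), they are ratios of canonical forms.
\end{proof}

Step 3. By Proposition \ref{two}(ii) and \eqref{lift}, $\mathcal{A}_t$ is of general type whenever $J^{\mathrm{cusp}}_{2,t}\ne0$. This covers all $t>180$. In the range $37\le t\le180$, the space $J^{\mathrm{cusp}}_{2,t}$ vanishes only for $t\in\mathcal{S}$ and for the $27$ values of $t$ in Table \ref{tab}. This can be read off from the standard tables of newforms \cite{LMFDB}, or checked with \eqref{dim}.

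For each of these values, Table \ref{tab} gives four blocks of index $t$. A block is specified by the indices $N$ of its three quarks $Q_{a,b}$, according to the following key.

\begin{center}\footnotesize
\setlength{\tabcolsep}{3pt}
\begin{tabular}{c|cccccccccccc}
$N$&3&7&12&13&19&21&27&28&31&37&39&43\\
$a,b$&1,1&1,2&2,2&1,3&2,3&1,4&3,3&2,4&1,5&3,4&2,5&1,6\\
\hline
$N$&48&49&52&57&61&67&73&75&76&79&84&97\\
$a,b$&4,4&3,5&2,6&1,7&4,5&2,7&1,8&5,5&4,6&3,7&2,8&3,8
\end{tabular}
\end{center}

\begin{table}[ht]
\caption{Four blocks of index $t$ and their invariants. The vectors $\alpha$ and $\varepsilon$ are written as strings of four digits.}\label{tab}
\footnotesize
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{r|cccc|cc|ccc}
$t$&$\phi_1$&$\phi_2$&$\phi_3$&$\phi_4$&$\sigma$&$\rho$&$\beta$&$\alpha$&$\varepsilon$\\
\hline
59&3,28,28&19,19,21&3,7,49&3,13,43&8&17&14,15,13,13&0010&0001\\
68&3,28,37&12,28,28&7,13,48&3,13,52&8&18&15,16,15,14&0011&0001\\
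69&7,31,31&13,28,28&7,13,49&7,19,43&8&18&15,16,15,15&0010&0001\\
71&19,21,31&12,28,31&13,21,37&13,27,31&7&17&2,1,2,2&0010&0101\\
75&13,31,31&19,28,28&13,13,49&13,19,43&8&18&16,17,16,16&0010&0001\\
76&12,21,43&21,27,28&7,21,48&3,21,52&8&19&16,17,16,15&0011&0001\\
78&19,28,31&7,28,43&13,13,52&7,19,52&8&19&17,16,16,16&0011&0101\\
81&19,31,31&7,37,37&13,19,49&13,31,37&8&18&2,1,1,2&0010&0211\\
87&13,31,43&13,37,37&13,13,61&7,37,43&9&20&17,18,17,17&0010&0001\\
94&21,21,52&27,28,39&12,21,61&12,39,43&9&20&18,19,18,18&0010&0001\\
95&21,31,43&21,37,37&13,21,61&12,31,52&9&20&18,19,18,18&0010&0001\\
96&13,31,52&28,31,37&7,28,61&7,37,52&9&21&18,19,18,18&0010&0001\\
98&12,43,43&28,31,39&21,28,49&7,39,52&8&21&18,19,19,18&0011&0001\\
100&12,31,57&21,31,48&12,13,75&3,13,84&10&22&18,19,18,16&0011&0001\\
104&21,31,52&28,37,39&12,31,61&3,49,52&9&22&19,20,19,18&0010&0001\\
105&31,31,43&31,37,37&13,31,61&7,49,49&9&21&19,20,19,19&0010&0002\\
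108&13,43,52&28,37,43&19,28,61&7,49,52&9&22&19,20,20,19&0010&0001\\
110&12,31,67&28,39,43&13,21,76&3,28,79&10&23&19,20,19,18&0011&0001\\
119&31,31,57&37,39,43&21,37,61&19,43,57&9&22&20,21,21,20&0010&0001\\
120&31,37,52&7,52,61&13,31,76&7,37,76&10&23&21,20,20,20&0011&0101\\
126&31,43,52&37,37,52&28,37,61&13,52,61&9&23&21,22,22,21&0011&0001\\
132&28,31,73&37,43,52&28,28,76&13,52,67&10&24&21,22,22,21&0010&0001\\
140&31,52,57&43,48,49&31,48,61&21,52,67&9&24&22,23,23,22&0011&0001\\
144&28,43,73&43,49,52&31,37,76&19,52,73&10&25&22,23,23,22&0010&0001\\
150&31,52,67&49,49,52&37,37,76&28,49,73&10&25&23,24,24,23&0010&0001\\
168&43,52,73&49,52,67&43,49,76&28,67,73&10&26&24,25,25,24&0010&0001\\
180&28,73,79&52,61,67&31,52,97&7,76,97&11&29&25,26,25,24&0011&0001
\end{tabular}
\end{table}

For $t=71$ all four blocks have $B=16$, and for $t=81$ all have $B=17$. In the other rows $\beta_k=B(\phi_k)$. So $\rho>B(\phi_k)$ in every case. For $t\notin\{71,78,81,120\}$ the matrix of Proposition \ref{three} is block triangular, with determinant $(\beta_2-\beta_1)\alpha_3\varepsilon_4\ne0$. For these four values of $t$ its determinant is $-1$. Proposition \ref{three} therefore applies to every row, which completes the proof. \qed

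\section{Examples}

We write out the smallest case of the table, and then show where the method stops.

\begin{ex}
Take $t=59$. The four blocks are
$$\frac{\vartheta_1^2\vartheta_2^3\vartheta_4^2\vartheta_6^2}{\eta^3},\qquad
\frac{\vartheta_1\vartheta_2^2\vartheta_3^2\vartheta_4\vartheta_5^3}{\eta^3},\qquad
\frac{\vartheta_1^3\vartheta_2^2\vartheta_3^2\vartheta_5\vartheta_8}{\eta^3},\qquad
\frac{\vartheta_1^4\vartheta_2\vartheta_3\vartheta_4\vartheta_6\vartheta_7}{\eta^3}.$$
Their invariants $(A,B,R)$ are $(6,14,16)$, $(5,15,14)$, $(8,13,16)$ and $(7,13,17)$. Hence
$$W(\zeta)=\det\begin{pmatrix}1&14&0&0\\1&15&0&0\\1&13&1&0\\1&13&0&1\end{pmatrix}\zeta^{25}+O(\zeta^{24})=\zeta^{25}+O(\zeta^{24}),$$
and the four lifts are canonical forms that define a dominant rational map $\mathcal{A}_{59}\dashrightarrow\mathbb{P}^3$. So the supersingular primes are not the primes $p$ for which $\mathcal{A}_p$ fails to be of general type.
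\end{ex}

\begin{ex}
For $t=41,47,80,84,90$ the space $J^{\mathrm{cusp}}_{3,t}$ has dimension three, so Proposition \ref{three} cannot apply. Its proof, using only the variables $\zeta$ and $u$, shows that $\mathcal{A}_t$ has Kodaira dimension at least two if there are three blocks for which the matrix with rows $(1,\beta_k,\alpha_k)$ is invertible. The following blocks have this property.
\begin{center}\footnotesize
\begin{tabular}{r|ccc|cc}
$t$&$\phi_1$&$\phi_2$&$\phi_3$&$\beta$&$\alpha$\\
\hline
41&3,19,19&7,7,27&3,7,31&12,12,11&011\\
47&7,19,21&3,13,31&3,7,37&13,12,12&001\\
80&21,28,31&13,19,48&7,21,52&17,17,16&011\\
84&19,28,37&13,28,43&7,28,49&18,17,17&001\\
90&28,31,31&13,28,49&7,31,52&18,18,17&011
\end{tabular}
\end{center}
Together with Theorem \ref{main}, this shows that $\mathcal{A}_t$ has Kodaira dimension at least two for every $t>72$ and for every prime $t\ge37$.
\end{ex}

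\end{document}
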